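\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\D}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{Step (#1).}}}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Roman{theorem}}
\newtheorem*{main}{Main Results}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title{Integrable deformations of Liouville metrics\\ on the torus are finite-gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
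\maketitle

\begin{abstract}
A folklore conjecture predicts that every integrable metric on the two-torus is a Liouville metric. We determine the structure of all deformations of a Liouville metric that destroy only finitely many rational tori and have first integrals analytic in the momenta. The deformation may be large and may change the conformal class. The invariant foliation is then algebraic in the momenta: it is given by a Loewner equation with one pole for each destroyed direction. The metric is Liouville exactly when these directions are orthogonal. Near a flat metric we obtain a complete classification, with one free periodic function for each direction.
\\[2mm]
\textbf{AMS Classes (2020):} 37J35, 37J39, 37J40, 53D25, 37K10.
\end{abstract}

\section{Introduction}
Let $g$ be a smooth Riemannian metric on the two-dimensional torus. By uniformization we may write
\begin{equation}\label{eq:metric}
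\D s^2=\E^{2\sigma(x)}\big((\D x^1)^2+(\D x^2)^2\big),\qquad x\in\T^2=\R^2/\Lambda .
\end{equation}
We call $g$ a \emph{Liouville metric} if $\E^{2\sigma}=f_1(x^1)+f_2(x^2)$ in some orthonormal coordinates on $\R^2$. Such metrics have integrable geodesic flow, and the folklore conjecture says that no others do.

Henheik \cite{Hen} proved a first-order rigidity theorem for conformal deformations, under restrictions on their Fourier spectrum. He conjectured that a deformation of a Liouville metric remains Liouville whenever it preserves all but finitely many rational invariant tori. Behind this lies the problem of describing the integrable metrics on $\T^2$ \cite[Question (Q2)]{Hen}. Its version in a neighborhood of a Liouville metric is posed in \cite[Question 1.4]{HKLV}.

We treat these deformations when the first integrals are analytic in the momenta. This includes polynomial and real-analytic integrals, and no non-degeneracy is required. The answer is a class larger than the Liouville class:
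\begin{quote}\it
Each destroyed direction contributes one simple pole to the invariant foliation, and the foliation has no other singularities in the complex momentum variable.
\end{quote}

\begin{main}
Let $(g_t)$ be a continuous deformation of a Liouville metric. Assume that it destroys only finitely many rational tori, and that every $g_t$ has a non-trivial first integral analytic in the momenta.
\begin{itemize}
\item[(i)] The invariant foliation of $g_t$ is given by
$\D\theta=\sum_j\cot(\theta-\theta_j(x))\,\xi_j$. Here $\theta$ is the angle of the velocity, the $\xi_j$ are $1$-forms on $\T^2$, and $j$ runs over the destroyed directions.
\item[(ii)] The metric $g_t$ is Liouville if and only if these directions are pairwise orthogonal.
\item[(iii)] It suffices to have such integrals on finitely many invariant zones covering phase space. Near a flat metric, the metrics with this property and with $N$ prescribed directions correspond bijectively to $N$-tuples of small periodic functions of one variable.
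\end{itemize}
\end{main}

Item (ii) gives rigidity for conformal deformations that preserve the tori considered in \cite{Hen}, with no restriction on size or Fourier spectrum. Item (iii) shows that the conjecture of \cite{Hen} fails for other finite sets of tori, and identifies all counterexamples in our class near a flat metric.

The proof studies invariant tori with \emph{complex} momenta. They solve an elliptic equation and form a Riemann surface, which plays the role of a spectral curve. We show that each destroyed torus opens a slit in this surface, and that nothing else is missing from it.

After fixing notation, we state the results in Section~\ref{sec:results} and discuss earlier work in Section~\ref{sec:context}. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:outlook} lists what remains open. Two analytic lemmas are proved in the appendices.

\subsection{The geodesic flow in isothermal coordinates}
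Put $e(\theta)=(\cos\theta,\sin\theta)$ and $e^\perp(\theta)=(-\sin\theta,\cos\theta)$. We identify vectors with $1$-forms, extend the dot product complex bilinearly, and write $u\wedge v=\det(u,v)$. Up to a change of time, the geodesic flow on $\T^2\times\R/2\pi\Z$ is generated by
\[
X=e(\theta)\cdot\nabla_x+\big(e^\perp(\theta)\cdot\nabla\sigma\big)\partial_\theta .
\]
The graph of a function $\theta:\T^2\to\C/2\pi\Z$ is invariant if
\begin{equation}\label{eq:pde}
e(\theta)\cdot\nabla\theta=e^\perp(\theta)\cdot\nabla\sigma .
\end{equation}
Equivalently, the $1$-form $p=\E^\sigma e(\theta)$ is closed. We denote its mean value by $c=\langle p\rangle\in\C^2$. Its period along $m\in\Lambda$ is $c\cdot m$, and $\langle p\wedge p'\rangle=c\wedge c'$ for closed forms.

\subsection{Chambers and eyes}
A direction $\alpha\in\R/2\pi\Z$ is \emph{rational} if $e(\alpha)$ is proportional to a lattice vector. It is \emph{exceptional} if, in addition, the shortest closed geodesics in the corresponding primitive class do not cover $\T^2$. This is what it means for the rational torus to be destroyed. All other directions are \emph{regular}.

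Suppose that only finitely many directions are exceptional. We use the following consequences of the theory of minimal geodesics \cite{Ban,Bia}. The minimal geodesics with a regular direction $\alpha$ form an invariant Lipschitz graph $\theta_\alpha$. These graphs are strictly increasing in $\alpha$. They vary continuously on each component of the set of regular directions, which we call a \emph{chamber}. At an exceptional direction they have two distinct one-sided limits, which agree exactly over the shortest closed geodesics. The closed region between these limits is the \emph{eye} of that direction. Every continuous invariant graph consists of minimal geodesics.

\section{Main results}\label{sec:results}
\subsection{Definitions and assumptions}
A \emph{zone} is the closed region between two graphs $\theta_{\alpha'}<\theta_{\alpha''}$. A real first integral $F$ on a zone is \emph{analytic in the momenta} if it extends to a smooth function, holomorphic in $\theta$, on a neighborhood of the zone in $\T^2\times\C/2\pi\Z$.

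Fix a finite symmetric set $\mathcal D$ of rational directions. When the conformal class varies, $\mathcal D$ is fixed as a set of homology classes. Our assumptions on a metric are the following.
\begin{itemize}
\item[\bf(P)] All exceptional directions belong to $\mathcal D$.
\item[\bf(I)] Every direction lies strictly between the boundary directions of a zone that carries a non-constant first integral analytic in the momenta.
\end{itemize}
A single non-constant integral of this kind on the unit tangent bundle gives (I). By a theorem of Bialy \cite{Bia}, it also gives (P) for some finite $\mathcal D$.

\begin{defi}
The metric \eqref{eq:metric} is a \emph{finite-gap metric} with $N$ gaps if there are smooth functions $\theta_1,\dots,\theta_N:\T^2\to\R/\pi\Z$, distinct at every point, and smooth real $1$-forms $\xi_j$ with
\begin{equation}\label{eq:xi}
\xi_j\cdot e(\theta_j)=0,\qquad \sum_j\xi_j=\D\sigma ,
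\end{equation}
such that the \emph{Loewner equation}
\begin{equation}\label{eq:loewner}
\D\theta=\sum_{j=1}^N\cot(\theta-\theta_j)\,\xi_j
\end{equation}
is completely integrable in the sense of Frobenius.
\end{defi}

By \eqref{eq:xi}, the vector field $X$ is tangent to the leaves of \eqref{eq:loewner}. Comparing poles, one finds that complete integrability is the following system of Gibbons--Tsarev type on $\T^2$:
\[
\xi_j\wedge\Big(\D\theta_j-\sum_{l\ne j}\cot(\theta_j-\theta_l)\xi_l\Big)=0,\qquad
\D\xi_j=\sum_{l\ne j}\frac{2\,\xi_j\wedge\xi_l}{\sin^2(\theta_j-\theta_l)} .
\]
For $N=2$, $\theta_1=0$ and $\theta_2=\pi/2$, it reduces to $\partial_1\partial_2\E^{2\sigma}=0$.

\subsection{Results}
Spaces of metrics carry the $C^\infty$ topology.

\begin{theorem}\label{thm:1}
Let $g_0$ be a Liouville metric or, more generally, a polynomially integrable metric.
\begin{itemize}
\item[(a)] If $(g_t)_{t\in[0,1]}$ is a continuous family of metrics satisfying {\rm(P)} and {\rm(I)}, then every $g_t$ is a finite-gap metric.
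\item[(b)] There is a neighborhood of $g_0$, depending on $\mathcal D$, in which every metric satisfying {\rm(P)} and {\rm(I)} is a finite-gap metric.
\end{itemize}
In both cases there is one gap for each pair of opposite exceptional directions, and the integrals in {\rm(I)} are constant on the leaves of \eqref{eq:loewner}.
\end{theorem}

No continuity of the integrals in $t$ is assumed, and no lower bound on the width of their domains of analyticity.

\begin{theorem}\label{thm:2}
A metric as in Theorem~\ref{thm:1} is a Liouville metric if and only if any two of its exceptional directions are opposite or orthogonal in the coordinates \eqref{eq:metric}.
\end{theorem}

For the classification, fix $\Lambda$ and let $\alpha_1,\dots,\alpha_N\in[0,\pi)$ represent $\mathcal D$. Put $e_j=e(\alpha_j)$ and $n_j=e^\perp(\alpha_j)$, and define $d_j>0$ by $\Lambda\cdot n_j=d_j\Z$. A \emph{profile} is a tuple $\rho=(\rho_1,\dots,\rho_N)$ of real functions $\rho_j\in C^\infty(\R/d_j\Z)$ with $\rho_j(0)=0$.

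\begin{theorem}\label{thm:3}
There is an injective map $\rho\mapsto\lambda_\rho$, defined for profiles of small $C^1$ norm, with the following properties.
\begin{itemize}
\item[(a)] The metric $\lambda_\rho|\D x|^2$ is finite-gap, is Liouville integrable with smooth integrals, and satisfies {\rm(P)} and {\rm(I)}. The direction $\alpha_j$ is exceptional exactly when $\rho_j\not\equiv0$. Moreover, $\lambda_\rho(0)=1$ and
\[
\lambda_\rho(x)=1+2\sum_j\rho_j(x\cdot n_j)+O\big(\|\rho\|_{C^1}^2\big).
\]
\item[(b)] If $\lambda$ is sufficiently close to $1$, $\lambda(0)=1$, and $\lambda|\D x|^2$ satisfies {\rm(P)} and {\rm(I)}, then $\lambda=\lambda_\rho$ for some $\rho$.
\end{itemize}
\end{theorem}

If $\rho_j\not\equiv0$ for two non-orthogonal directions, then $t\mapsto\lambda_{t\rho}$ is an integrable deformation of a flat metric through non-Liouville metrics, and it destroys only finitely many rational tori.

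\section{Integrable metrics on the torus: earlier work}\label{sec:context}
\subsection{Rigidity and flexibility}
Hopf's theorem \cite{Hopf} is the case without exceptional directions: the metric is flat. Bialy \cite{Bia} described the phase portrait outside the eyes for integrals analytic in the momenta. Kozlov and Denisova \cite{KD} reduced polynomial integrals to degree at most two when the conformal factor is a trigonometric polynomial. Corsi and Kaloshin \cite{CK} constructed non-Liouville metrics that are integrable in a cone of directions.

The deformation theorems of \cite{Hen,HKLV} expand in the deformation parameter and, when both $f_i$ are non-constant, require trigonometric polynomials. They do not assume (I), so they are not contained in Theorem~\ref{thm:2}. For billiards, the analogue of the perturbative problem is the local Birkhoff conjecture, proved in \cite{ADK,KS}.

\subsection{Sources of the method}
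Polynomial integrals lead to semi-Hamiltonian systems whose Riemann invariants are the fiberwise critical values of the integral \cite{BM,MP}. The link between such systems and Loewner equations is due to Gibbons and Tsarev \cite{GT}. Our construction of $\lambda_\rho$ is a doubly periodic form of the hodograph method of Tsarev \cite{Tsa} and Krichever \cite{Kri}. The term \emph{finite-gap} is suggested by Hochstadt's theorem for Hill's equation \cite{Hoc}.

Complex solutions of the eikonal equation, and the convex functional used in Section~\ref{sec:proof2}, were studied by Magnanini and Talenti \cite{MT}. They are holomorphic curves in the transport twistor space of Bohr and Paternain \cite{BoP}; see also \cite{LM}. The Monge--Amp\`ere identity in Section~\ref{sec:proof2} is modeled on the one for Harnack curves in \cite{KOS}. Lemma~\ref{lem:caustic} uses the transversality of the flow to the singular curves of an invariant torus, as in Bialy and Polterovich \cite{BiP}.

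\section{Proofs}\label{sec:proofs}
A \emph{complex torus} is a smooth solution of \eqref{eq:pde} on $\T^2$ with $\Im\theta>0$. Let $G$ be the set of complex tori, and let $\theta(x,\cdot)$ denote evaluation at $x$. Through $\E^{\I\theta}$ we regard the half-cylinder $\Im\theta>0$, together with $+\I\infty$, as the unit disc. The next lemma holds for every metric and is proved in Appendix~\ref{app:A}.

\begin{lem}\label{lem:basic}
Let $w=c\cdot e$ for a real unit vector $e$.
\begin{itemize}
\item[(a)] Distinct complex tori differ at every point. Local solutions with $\Im\theta>0$ have the unique continuation property.
\item[(b)] $G$ is a Riemann surface on which $c$ and all $\theta(x,\cdot)$ are holomorphic. The maps $w$ and $\Im c$ are injective local diffeomorphisms.
\item[(c)] The tori with large $w$ form a punctured neighborhood of a point $\infty$, which $\theta(x,\cdot)$ maps onto a punctured neighborhood of $+\I\infty$. There $p=c+O(1/|c|)$ and $\D_x\theta\to-\I\,\D\sigma$. Compact subsets of $G\cup\{\infty\}$ persist, and vary continuously, under small changes of the metric.
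\item[(d)] One has $\Re(c-c')\wedge\Im(c-c')\ge0$. A bound on $w$ or on $\Im c$ gives a bound on $\|p\|_{L^2}$, and on such bounded sets
\[
\|\Im p-\Im p'\|_{L^2}^3\le C\min\big(|w-w'|,\,|\Im c-\Im c'|\big).
\]
\item[(e)] On an open set where $\Im\theta\ge\delta>0$, the functions $\E^{\I\theta}$ are locally precompact in $C^\infty$. If this holds on all of $\T^2$, their limits lie in $G\cup\{\infty\}$.
\end{itemize}
The estimates are locally uniform in the metric.
\end{lem}

\subsection{Proof of Theorem~\ref{thm:1}}
The proof has four steps.
\begin{itemize}
\item[\bf(i)] Attach a collar of complex tori to each chamber.
\item[\bf(ii)] If these collars are connected to $\infty$, show that every eye opens a slit in $G$.
\item[\bf(iii)] Deduce the Loewner equation.
\item[\bf(iv)] Show that the connection to $\infty$ persists along the deformation.
\end{itemize}
In the first three steps we fix a metric satisfying (P) and (I).

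\step{i} Let $F$ be an integral as in (I). It is constant on every graph $\theta_\alpha$ in its zone. For irrational $\alpha$ this holds because all orbits accumulate on one minimal set, and the other cases follow by continuity. Hence no function $F(x,\cdot)$ is constant. Otherwise $F$ would take one value on all these graphs, and therefore on the whole zone.

Let $K\subset\R$ consist of the critical values of $F$ on the zone and its values on the two boundary graphs. This is a compact null set by Sard's theorem.

We shall repeatedly use the following observation.
\begin{itemize}
\item[\bf(R)] Given $(x_0,\theta_0)$, there are arbitrarily small discs $\Delta$ about $\theta_0$ with the following property: for some neighborhood $V$ of $x_0$ and some $\eps>0$, one has $|F-F(x_0,\theta_0)|>2\eps$ on $\overline V\times\partial\Delta$.
\end{itemize}
Thus a continuous family of roots of $F(x,\theta)=f$ cannot leave $\Delta$ while $x\in\overline V$ and $f$ stays within $\eps$ of $F(x_0,\theta_0)$. In particular, continuous branches of roots are equicontinuous in $x$. Also, a family of roots over a half-disc of parameters extends continuously to the boundary if $f$ does, because its cluster sets are connected and finite.

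\begin{lem}\label{lem:collar}
Near a regular direction, the graphs $\theta_\alpha$ extend to a smooth family of solutions $\theta(x,\zeta)$, holomorphic in $\zeta=\theta(x_0)$, with $\partial_\zeta\theta>0$ for real $\zeta$. For $\Im\zeta>0$ these are complex tori.
\end{lem}
\begin{proof}
Put $f(\zeta)=F(x_0,\zeta)$. Suppose first that $\zeta$ is real and $f(\zeta)\notin K$. The corresponding graph is Lipschitz and lies in a regular level surface, so $F_\theta\neq0$ on it. The implicit function theorem gives the assertion there.

In general, take a small upper half-disc $D$ about the given parameter. Start from a nearby parameter of the first kind, and let $\Omega$ be the resulting component of $D\cap\theta(x_0,G)$. By (R) and the identity theorem, its tori stay near the given graph and satisfy $F=f(\zeta)$.

At a point of $\partial\Omega\cap D$, a limit of these tori takes a real value somewhere, by Lemma~\ref{lem:basic}(e). It therefore meets one of the graphs $\theta_\alpha$. If $f(\zeta)\notin K$, this graph consists of simple roots, so the limit coincides with it. That contradicts $\Im\zeta>0$.

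Hence $\partial\Omega\cap D\subset f^{-1}(K)$ has length zero. By Painlev\'e's theorem each $\theta(x,\cdot)$ extends holomorphically to $D$, and its imaginary part is positive by the minimum principle. Thus $\Omega=D$. The boundary values are continuous, and they are the real graphs on a dense set of parameters. Schwarz reflection gives the extension and $\partial_\zeta\theta>0$. Smoothness in $x$ follows from Cauchy's formula on a contour that crosses the real axis outside $f^{-1}(K)$.
\end{proof}

These tori form a connected \emph{collar} along each chamber. We introduce the condition
\begin{itemize}
\item[\bf(C)] Every collar lies in the component of $G\cup\{\infty\}$ containing $\infty$.
\end{itemize}

Along a smooth family of real invariant graphs with $\dot\theta>0$, the closed form $\dot p$ vanishes on the geodesics of the graph, and $p\wedge\dot p>0$. Therefore
\begin{equation}\label{eq:cdot}
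\dot c\ \text{ is a positive multiple of }\ e^\perp(\alpha).
\end{equation}

\step{ii} The next lemma restricts the way in which complex tori can become real.

\begin{lem}\label{lem:caustic}
Let $\theta_*:\T^2\to\C/2\pi\Z$ be continuous with $\Im\theta_*\ge0$. Suppose that $P=\{\Im\theta_*=0\}$ is non-empty, that the graph over $P$ lies in the zone of $F$, and that $F(x,\theta_*(x))=f\notin K$ near $P$. Then $P$ contains a smooth non-contractible simple closed curve.
\end{lem}
\begin{proof}
The real level set $L=\{F=f\}$ is a closed invariant surface. Differentiating $XF=0$ in $\theta$ shows that, at points of $L$ where $F_\theta=0$,
\begin{equation}\label{eq:transv}
e\cdot\nabla_xF=0,\qquad XF_\theta=-e^\perp\cdot\nabla_xF\neq0 .
\end{equation}

We first show that $P$ has interior points. Let $x_0\in P$, and let $k$ be the multiplicity of the root $\theta_*(x_0)$. If $k=1$, the nearby roots are real. If $k=2$, the discriminant has non-zero differential, so both roots are real on one side of a curve through $x_0$.

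If $k\ge3$, then \eqref{eq:transv} says that $\partial(F,F_\theta)/\partial x$ is invertible. Hence the smooth equations
\[
\Re F=f,\qquad \Im F/\Im\theta=0
\]
locally determine $x$ as a function of the complex variable $\theta$. If $P$ had empty interior, the graph of $\theta_*$ would satisfy these equations near $x_0$ by density. Then $\theta_*$ would be injective near $x_0$, hence open. This contradicts $\Im\theta_*\ge0=\Im\theta_*(x_0)$.

By Sard's theorem for the projection $L\to\T^2$, the graph of $\theta_*$ therefore meets a component $A$ of $L\setminus\{F_\theta=0\}$. The intersection is open and closed in $A$, so the graph contains $A$. If $A$ is compact, then $P=\T^2$. Otherwise, by \eqref{eq:transv}, $\partial A$ contains a circle transverse to $X$. Push it slightly into $A$ and project. The result is a simple closed curve in $P$ transverse to $e(\Re\theta_*)$. This vector field has no zeros on $\T^2$, so the curve cannot bound a disc.
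\end{proof}

Fix an exceptional direction $\alpha$, a shortest closed geodesic $\gamma$ in this direction, and an integral $F$ on a zone around its eye. Use $w=c\cdot e(\alpha)$ to identify $G$ with an open subset of $\C$. By \eqref{eq:cdot}, $w$ increases as we approach $\alpha$ through either adjacent chamber. The two limits are equal, because both boundary graphs of the eye contain $\gamma$. Call this limit $\ell$, and fix $w_0<\ell$ close to it.

Call a real point \emph{good} if it is the center of a disc whose non-real points lie in $G$, and $\theta(x,w)$ extends continuously to the product of $\T^2$ with each closed half-disc. Write $\theta^\pm$ for the boundary values from above and below. The points of $[w_0,\ell)$ are good, and there $\theta^\pm$ are the graphs of the two chambers.

At a good point, $\Im p^+=\Im p^-$ by Lemma~\ref{lem:basic}(d). Since $\Im p=\E^\sigma\sinh(\Im\theta)\,e^\perp(\Re\theta)$, the functions $\theta^\pm(\cdot,w)$ are real on the same compact set $P_w$ and agree outside it. Moreover, $w\in G$ if and only if $P_w=\emptyset$.

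\begin{lem}\label{lem:slit}
Assume {\rm(C)}. There is $a\ge\ell$ such that all points of $[w_0,a]$ are good, the sets $P_w$ are non-empty and decrease on this interval, and the points immediately to the right of $a$ belong to $G$.
\end{lem}
\begin{proof}
Let $a$ be maximal such that $[w_0,a)$ consists of good points outside $G$. Then $\ell\le a<\infty$ and $a\notin G$.

\emph{1. A lower bound.} By (C), a path in $G$ joins the two sides of $[w_0,\ell)$. It misses $[w_0,a']$ for some $a'>a$. Let $\ell\le w_1<a'$, and suppose that $[w_0,w_1]$ consists of good points. By following both sides of this interval, we obtain from the path a Jordan curve $\mathcal L\subset G\cup\{w_1\}$. It meets $[w_0,a']$ only at $w_1$, where it crosses vertically.

For $x\notin P_{w_1}$, the image $\theta(x,\mathcal L)$ is a Jordan curve in the open unit disc. Points just to the left of the vertical piece are connected in $G\setminus\mathcal L$ to the collars, where $\Im\theta\to0$. They are therefore mapped outside this curve. Since $\theta(x,\cdot)$ is injective and open, points just to the right are mapped inside. Consequently
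\begin{equation}\label{eq:shield}
\Im\theta(x,w)\ge\min_{\mathcal L}\Im\theta(x,\cdot)>0\qquad(x\notin P_{w_1})
\end{equation}
throughout the components of $G\setminus\mathcal L$ containing those points. In particular, $P_w$ decreases on any interval of good points in $[w_0,a']$ starting at $w_0$. It remains only to show that $a$ is good, since maximality then gives the last assertion.

\emph{2. The value of $F$.} Let $x\in P_{w_1}$ with $w_1<a$. Then $\theta^\pm(x,\cdot)$ are real on $[w_0,w_1]$. By reflection, $\theta^+$ is strictly increasing and $\theta^-$ is strictly decreasing there. For $w\ge\ell$ they stay in the eye, since all values just above a chamber are already taken by its collar.

From now on we work in the upper half-plane; the lower one is treated in the same way. For $x'$ near $x$, the function $F(x',\theta(x',w))$ is holomorphic just above $[w_0,w_1]$. On $[w_0,\ell)$ it is independent of $x'$. It is thus the continuation $f(w)$ of one function, the same for all $x\in P_{w_1}$.

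Put $P=\bigcap_{w<a}P_w\neq\emptyset$. For $x\in P$, the function $\theta^+(x,w)$ has a limit as $w\uparrow a$. Hence $f(w)$ has a limit $f_*$. Apply (R) at these limit points. For each of them, first choose $w_1$ close to $a$, and then shrink the neighborhood of $x$ so that the preceding paragraph applies at $w_1$. This gives finitely many pairs $(V_i,\Delta_i)$ with $P\subset V:=\bigcup V_i$, and a common $\eps$, such that
\begin{equation}\label{eq:trap}
\theta(\overline V_i,w)\subset\Delta_i,\qquad |F(x,\theta(x,w))-f_*|<\eps\quad(x\in\overline V)
\end{equation}
just above a final segment of $[w_0,a)$.

Let $D$ be a small open upper half-disc about $a$. Let $\Omega$ be the component adjacent to this segment of the set of $w\in G\cap D$ satisfying \eqref{eq:trap}. On $\Omega$, the value $f(w)=F(x,\theta(x,w))$ is independent of $x\in V$. By \eqref{eq:shield}, $\Im\theta$ is bounded below outside a compact subset of $V$, provided $D$ is small. Hence, by (R) and Lemma~\ref{lem:basic}(e), the closure $\mathcal K$ of these tori in the uniform topology is compact. The functions $f$ and $w$ are continuous on $\mathcal K$.

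We claim that $f(w)\to f_*$ as $w\to a$ in $\Omega$. By Lemma~\ref{lem:basic}(d), all elements of $\mathcal K$ with $w=a$ have the same $\Im p$.
\begin{itemize}
\item If $a>\ell$, then $P$ misses $\gamma$, since the eye has one-point fibers over $\gamma$ and $\theta^+$ is strictly increasing. Thus $V\setminus P\ne\emptyset$. There $\Im p\neq0$ by \eqref{eq:shield}, so $\Im p$ determines $\theta$ and hence $f$.
\item If $a=\ell$, these elements are real and $\int_\gamma p$ is the length of $\gamma$. They are therefore tangent to $\gamma$, which again determines $f$.
\end{itemize}
This proves the claim. Shrink $D$ so that $|f-f_*|<\eps/2$ on $\Omega$. Then every element of $\mathcal K\setminus\Omega$ with $w\in D$ takes a real value somewhere.

\emph{3. There is no such element.} Suppose that $\theta_*$ is one, and that $\theta_*(x)$ is real. An element of $\mathcal K$ is determined by its restriction to $V$, by unique continuation. At each point of $V$ there are only finitely many roots with a given $f$. Thus the level sets of $f$ in $\mathcal K$ are totally disconnected. We can therefore choose an open neighborhood $\mathcal U\subset\mathcal K$ of $\theta_*$, on which $w\in D$, such that $f\neq f(\theta_*)$ on $\partial\mathcal U$.

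The open set $O=\theta(x,\Omega\cap\mathcal U)$ lies in the upper half-plane and accumulates at the real point $\theta_*(x)$. Its boundary thus separates every small disc about that point. The closed set $\{F(x,\cdot)\in K\cup\{F|_\gamma\}\}$ is totally disconnected and separates no disc. Hence $\partial O$ has points outside this set arbitrarily close to $\theta_*(x)$.

Such a point equals $\theta'(x)$ for some $\theta'\in\overline{\mathcal U}$. It does not come from $\partial\mathcal U$, because $f(\theta')$ is close to $f(\theta_*)$. It does not come from $\Omega\cap\mathcal U$, because $O$ is open. So $\theta'$ takes a real value, and Lemma~\ref{lem:caustic} gives a non-contractible simple closed curve on which $\theta'$ is real.

This curve misses $\gamma$. Indeed, a real value over $\gamma$ is either the tangent of $\gamma$ or lies in a chamber. The first case is excluded by the choice of $f(\theta')$. In the second, $\theta'$ would be a limit of collar tori with real limiting $w$. The curve is therefore homologous to $\pm\gamma$, and the period of $p$ along it is real. This contradicts $w(\theta')\in D$.

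Thus $\Omega=D$. By Lemma~\ref{lem:basic}(d) and compactness, $\Im p$ extends continuously to $\T^2\times\overline D$. So does $\theta$ wherever $\Im p\ne0$. We check that $f$ extends at each boundary point near $a$. If $\Im p$ does not vanish identically there, it is non-zero somewhere in $V$, which suffices. Otherwise all limits are real invariant graphs. They then have $w\le\ell$, so the point is either $a$ or a point already known to be good. Now (R) extends $\theta$ over $V$ as well, and $a$ is good.
\end{proof}

\step{iii} We call $[\ell,a]$ the \emph{slit} of the direction $\alpha$.

\begin{prop}\label{prop:structure}
Assume {\rm(P)}, {\rm(I)} and {\rm(C)}. Then the conclusions of Theorem~\ref{thm:1} hold. Moreover, $\Im c(G)$ contains the complement of the lines $\R e^\perp(\alpha)$ with $\alpha$ exceptional.
\end{prop}
\begin{proof}
Fix a slit, and put $r(x)=\max\{w:x\in P_w\}$. By Morera's theorem, $\theta(x,\cdot)$ is holomorphic across $(r(x),a]$. It remains injective, since it is open and injective on a dense open set. It maps the two banks of $[w_0,r(x)]$ monotonically onto adjacent real intervals.

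Going along all chambers and around all slits gives a closed chain in the boundary of $G$. Its image under $\theta(x,\cdot)$ is the unit circle traversed once, together with the images of the intervals $(r(x),a]$, each traversed back and forth.

Let $\mathcal L\subset G$ be a Jordan curve following this chain closely. As in \eqref{eq:shield}, the component $G'$ of $(G\cup\{\infty\})\setminus\mathcal L$ on the side away from the chain is mapped into the interior of $\theta(x,\mathcal L)$, for every $x$. By Lemma~\ref{lem:basic}(e), $G'\cup\mathcal L$ is compact. Its image is therefore the whole closed interior. Letting $\mathcal L$ tend to the chain, we conclude:
\begin{equation}\label{eq:onto}
\begin{gathered}
\theta(x,\cdot)\ \text{maps $G$, with the intervals $(r(x),a]$ filled in,}\\
\text{biholomorphically onto }\{\Im\theta>0\}.
\end{gathered}
\end{equation}
Also, $G$ is compactified by $\infty$ and the chain. On the chain, $\Im c$ lies on the stated lines or vanishes. Hence $\Im c(G)$ is open and closed in each complementary sector, and it meets each sector near infinity. (If there are no exceptional directions, the sector is $\R^2\setminus\{0\}$.)

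Number the pairs of opposite slits by $j$. Near the $j$-th slit, the inverse of $\theta(x,\cdot)$ extends by reflection to a holomorphic function $w_j(x,\theta)$, which is at most two-to-one. Its only critical point is the non-degenerate real point $\theta_j(x)$ where the two intervals meet. We can bound its domain by the image of a fixed path around the slit, together with the conjugate curve. This contour depends smoothly on $x$. By Cauchy's formula, $w_j$ is smooth in $(x,\theta)$, and hence $\theta_j$ is smooth.

Let $\omega(x,\theta)$ be the differential at $x$ of the solution through $(x,\theta)$. Near the $j$-th slit, $\omega=-\D_xw_j/\partial_\theta w_j$. By \eqref{eq:onto}, Lemma~\ref{lem:collar} and reflection, $\omega(x,\cdot)$ is meromorphic on the whole cylinder. It is $\pi$-periodic, because $p\mapsto-p$ preserves $G$. It has at most simple poles at the $\theta_j$, with residues
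\begin{equation}\label{eq:residue}
\xi_j=-\D r_j\big/\partial_\theta^2w_j(x,\theta_j),\qquad r_j(x)=w_j(x,\theta_j(x)).
\end{equation}
Finally, it tends to $\mp\I\,\D\sigma$ at $\pm\I\infty$. Liouville's theorem gives $\omega=\sum\cot(\theta-\theta_j)\xi_j$ and $\sum\xi_j=\D\sigma$.

By \eqref{eq:pde}, $e(\theta)\cdot\omega$ has no poles, so $\xi_j\cdot e(\theta_j)=0$. The Frobenius condition and the identity $\D_xF+F_\theta\,\omega=0$ hold on the chambers, hence everywhere by analyticity in $\theta$.
\end{proof}

\step{iv} We show that (C) holds for $g_0$, and that it is open and closed among metrics satisfying (P) and (I). For part (b) of the theorem we first enlarge $\mathcal D$ so that $g_0$ satisfies (P). Recall that the isothermal coordinates can be chosen to depend continuously on the metric.

\emph{The initial metric.} A polynomial integral $F$ is entire in $\theta$. It is constant on each complex torus, being holomorphic for the complex structure defined by $e(\theta)\cdot\nabla$. Let $U$ be a component of $\{\Im\theta>0,\ \Im F(x_0,\theta)\ne0\}$ that meets the image of a given collar. Tori whose values of $F$ converge to a non-real number have $\Im\theta$ bounded below. Hence $\theta(x_0,G)\cap U$ is open and closed in $U$. By the maximum principle $U$ is unbounded, so it connects the collar to $\infty$.

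\emph{Openness.} Suppose that $g$ satisfies (C). Choose a direction with Diophantine rotation vector in each component of the complement of $\mathcal D$. By Lemma~\ref{lem:collar} and the Liouville--Arnold theorem, the flow on its graph is smoothly linearizable. For every nearby metric, Lemma~\ref{lem:bridge} gives a path of complex tori that starts at the graph with the same direction. By Lemma~\ref{lem:basic}(a), the path begins in the collar. Its other endpoint depends continuously on the metric. For $g$ this endpoint is joined to $\infty$ by a compact path, and that path persists by Lemma~\ref{lem:basic}(c).

\emph{Closedness.} Let $g_n\to g$, where the $g_n$ satisfy (C). Take a point in one of the open sectors cut out by the lines $\R e^\perp(\alpha)$, $\alpha\in\mathcal D$. Join it, within the sector, to a point so large that Lemma~\ref{lem:basic}(c) applies uniformly in $n$.

By Proposition~\ref{prop:structure}, this path lifts through $\Im c$ to $G(g_n)$. In the $w$-plane the lifts are uniformly bounded. By Lemma~\ref{lem:basic}(d), moving a small fixed distance from a lift keeps $\Im c$ in a compact subset of the sector. Hence $G(g_n)$ contains a neighborhood of the lift whose width is independent of $n$.

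Harnack's inequality for the positive harmonic functions $\Im\theta(x,\cdot)$ now gives a lower bound along the lifts, uniform in $x$ and $n$. By Lemma~\ref{lem:basic}(e), $\Im c(G(g))$ contains all the sectors. Their preimages are connected to $\infty$. Every collar of $g$ has open image under $\Im c$, so it meets one of these preimages. Thus $g$ satisfies (C).

Together with Proposition~\ref{prop:structure}, this proves Theorem~\ref{thm:1}. \qed

\subsection{Proof of Theorem~\ref{thm:2}}\label{sec:proof2}
For a Liouville metric, the graphs $p=(\pm\sqrt{f_1+s},\pm\sqrt{f_2-s})$ with $-\min f_1<s<\min f_2$ realize all directions off the axes. Hence only the axes can be exceptional.

Conversely, choose orthonormal coordinates whose axes contain the exceptional directions. The metric satisfies (C) by Step (iv). By Proposition~\ref{prop:structure}, every $b$ off the axes equals $\Im c$ for a unique complex torus. Define
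\[
\Phi(b)=\big\langle\phi(x,\Im p)\big\rangle,\qquad
\phi(x,u)=\int_0^{|u|}\sqrt{\E^{2\sigma}+s^2}\,\D s .
\]
The function $\Phi$ is even, and it extends continuously to $\R^2$ by Lemma~\ref{lem:basic}(d). Since $\nabla_u\phi(x,\Im p)\cdot h=\Re p\wedge h$, we have
\begin{equation}\label{eq:gradPhi}
\partial_1\Phi=-\Re c_2,\qquad \partial_2\Phi=\Re c_1 .
\end{equation}
On the Riemann surface $G$ one has $\D c_1\wedge\D c_2=0$. The real part of this identity is $\det D^2\Phi=1$. By Lemma~\ref{lem:basic}(d), the Hessian is positive definite.

Consider $\Psi(b)=\Phi(b_1,b_2)-\Phi(-b_1,b_2)$. It vanishes on both axes, because $\Phi$ is even. It tends to zero at infinity. Indeed, $\Im p-b$ has mean zero and size $O(1/|b|)$, so $\Phi(b)=\langle\phi(x,b)\rangle+o(1)$, and the main term depends only on $|b|$. In each quadrant, $\Psi$ is a difference of two convex solutions of the same Monge--Amp\`ere equation, so it solves a linear elliptic equation. The maximum principle gives $\Psi=0$.

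By \eqref{eq:gradPhi}, the map $\iota(c_1,c_2)=(\bar c_1,-\bar c_2)$ therefore preserves the part of $G$ over the quadrants. Along $b_1=0$ it is conjugation in the coordinate $c_1$. Along $b_2=0$ it is conjugation in the coordinate $c_2$, followed by $p\mapsto-p$. It thus extends across the axes, including the intervals filled in in \eqref{eq:onto}.

For each $x$ we obtain an antiholomorphic automorphism of the half-cylinder. At infinity it is asymptotic to $\theta\mapsto-\bar\theta$, so it equals this map. Consequently, if $(p_1,p_2)$ is a complex torus, then $(\bar p_1,-\bar p_2)$ is closed as well. This forces $\partial_2p_1=\partial_1p_2=0$, and hence
$\E^{2\sigma}=\Re p_1(x^1)^2+\Re p_2(x^2)^2$. \qed

\subsection{Proof of Theorem~\ref{thm:3}}
We solve a linear gluing problem, use it to construct first the curve $c(\zeta)$ and then the metric, and finally prove completeness.

\step{i} Fix a small $\delta>0$ such that the discs of radius $10\delta$ about the points $\alpha_j$ and $\alpha_j+\pi$ are disjoint. Let $Y$ be $\C/2\pi\Z$ with the corresponding closed discs of radius $\delta$ removed. Call a function \emph{antiperiodic} if it changes sign under $\zeta\mapsto\zeta+\pi$. For $h$ holomorphic on an annulus about $\alpha_j$, define, for $\zeta$ outside the contour,
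\[
[h]_j(\zeta)=\frac1{2\pi\I}\oint\frac{h(\zeta')\,\D\zeta'}{\sin(\zeta-\zeta')}.
\]
This function is antiperiodic, and $h-[h]_j$ extends holomorphically over the disc. Every bounded antiperiodic holomorphic function $S$ on $Y$ equals $\sum_j[S]_j$.

Let $\varphi_j$ be small bounded antiperiodic functions, with $\varphi_j$ holomorphic outside the $j$-th pair of discs, and put
\begin{equation}\label{eq:curve}
c(\zeta)=e(\zeta)+\sum_j\varphi_j(\zeta)\,n_j .
\end{equation}
The function $w_j=c\cdot e_j$ does not involve $\varphi_j$. It is holomorphic on $|\zeta-\alpha_j|<9\delta$ and close to $\cos(\zeta-\alpha_j)$. Hence $w_j=\ell_j-v^2/2$ for a constant $\ell_j$ and a coordinate $v=v_j$ close to $2\sin\frac{\zeta-\alpha_j}2$. Let $A_j=\{|\zeta-\alpha_j|>\delta,\ |v|<4\delta\}$. Let $\mathcal E$ be the Banach algebra of bounded even holomorphic functions on $|v|<4\delta$.

\begin{lem}\label{lem:glue}
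Let $q_j$ be odd holomorphic functions on $\delta/2<|v|<5\delta$, uniformly close to $v$, and let $h_j$ be bounded and holomorphic on $A_j$. There are a unique bounded antiperiodic holomorphic function $S$ on $Y$ and unique $a_j,b_j\in\mathcal E$ such that
\[
S=h_j+a_j+b_jq_j\quad\text{on }A_j\quad\text{for all }j.
\]
They are bounded in terms of the $h_j$ and depend holomorphically on the data, including $\varphi$. The same holds when only one pair of discs is removed.
\end{lem}
\begin{proof}
Put $k_j=h_j+b_j(q_j-v)$. The conditions are equivalent to $S=\sum_l[k_l]_l$ and
\[
a_j+b_jv=\sum_l[k_l]_l-k_j .
\]
The right side is bounded and holomorphic on the fixed disc $|v|<4\delta$. It depends on the $b_l$ through an operator of norm $O(\max\|q_l-v\|)$, given by Cauchy integrals that are holomorphic in the data. A Neumann series solves the system.
\end{proof}

\step{ii} Given a small profile, put $Q_j(v)=d_j^{-1}\int_0^{d_j}\sqrt{v^2+2\rho_j(y)}\,\D y$, with the branch close to $v$. We require
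\begin{equation}\label{eq:period}
c\cdot n_j\in\mathcal E+\beta_jQ_j\quad\text{on }A_j,\qquad\text{for some }\beta_j\in\mathcal E .
\end{equation}
Replace the summand $\varphi_j$ on the left by an unknown $\widetilde\varphi_j$. Lemma~\ref{lem:glue}, for one pair of discs, determines $\widetilde\varphi_j$. For $\rho=0$ it vanishes, since $c\cdot n_j-\varphi_j$ is holomorphic on the disc.

Thus $\varphi\mapsto\widetilde\varphi$ is holomorphic on a fixed ball and of size $O(\|\rho\|_{C^0})$. By Cauchy's estimate it is a contraction on a smaller ball. Hence \eqref{eq:period} has a unique small solution. It is real for real $\zeta$ by uniqueness, and $\beta_j=\beta^0+O(\|\rho\|_{C^0})$, where $\beta^0=\sqrt{1-v^2/4}$.

\step{iii} For $(x,y)\in\R^2\times\R^N$, put $q_j=\sqrt{v^2+2\rho_j(y_j)}$. By Lemma~\ref{lem:glue} there is a unique antiperiodic $S$ on $Y$, with $S-x\cdot e(\zeta)$ bounded, such that
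\begin{equation}\label{eq:S}
S=\beta_j\int_0^{y_j}\sqrt{v^2+2\rho_j(s)}\,\D s+a_j+b_jq_j\quad\text{on }A_j .
\end{equation}
We impose the hodograph equations
\begin{equation}\label{eq:hodo}
b_j\big|_{v^2=-2\rho_j(y_j)}=0,\qquad j=1,\dots,N .
\end{equation}
For $\rho=0$, one has $S=x\cdot e(\zeta)$, and the left sides equal $x\cdot n_j-y_j$. For small $\rho$ they are $C^1$-close to these functions on bounded sets. By \eqref{eq:period}, the translation $(x,y_j)\mapsto(x+m,y_j+m\cdot n_j)$ with $m\in\Lambda$ adds $m\cdot c$ to $S$ and leaves the $b_j$ unchanged. So \eqref{eq:hodo} has a unique smooth solution with $y_j-x\cdot n_j$ small. This difference is periodic and $O(\|\rho\|_{C^1})$ in $C^1$. At $x=0$ we have $y=0$ and $S=0$.

Substitute $y=y(x)$ and put $p=\D_xS$. For each $\zeta\in Y$ this is a closed periodic form with mean $c(\zeta)$. On $A_j$,
\[
p=\beta_jq_j\,\D y_j+\D a_j+q_j\,\D b_j+\frac{b_j}{q_j}\rho_j'\,\D y_j .
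\]
By \eqref{eq:hodo}, $b_j$ is divisible by $q_j^2$ in $\mathcal E$. Hence $p$ is holomorphic in the variable $q_j$ on a full disc.

Fill the holes of $Y$ with these discs and add $\pm\I\infty$. On the resulting sphere, $p$ has only two simple poles, at which $p=e(\zeta)+O(\E^{-|\Im\zeta|})$. Therefore $p\cdot p$ has no poles. It equals a real number $\lambda_\rho(x)=\E^{2\sigma(x)}$ close to $1$. At $x=0$ the sphere is the standard one and $p=e(\zeta)$, so $\lambda_\rho(0)=1$.

Write $p=\E^\sigma e(\theta)$. The function $\E^{\I\theta}=\E^{-\sigma}(p_1+\I p_2)$ has a single simple pole, so it identifies our sphere with the compactified $\theta$-cylinder. Since the forms $p(\cdot,\zeta)$ are closed, $\zeta(x,\theta)$ is a regular first integral outside the discs. On the $j$-th disc, the function
\[
w_j=r_j(x)-q_j^2/2,\qquad r_j=\ell_j+\rho_j(y_j),
\]
is a first integral by the identity theorem.

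The real levels of $\zeta$, and the levels $w_j<\min r_j$, are smooth invariant graphs. Those with rational direction consist of closed geodesics, by the Liouville--Arnold theorem. As $w_j\uparrow\min r_j$, the two graphs in a level converge to graphs that touch, and which thus have the same direction. On these levels $w_j=c\cdot e_j$, so this direction is $\alpha_j$ by \eqref{eq:cdot}. If $\rho_j\not\equiv0$, the two limits differ and $\alpha_j$ is exceptional. If $\rho_j\equiv0$, then $q_j$ is a regular integral and $\alpha_j$ is regular. This proves (P) and (I).

To obtain a global smooth integral, divide phase space into zones along regular graphs. On each zone compose the local integral with a strictly monotone function that is flat at the boundary values, and multiply by such factors so that the result vanishes to infinite order on the boundary graphs. The factors can be chosen so that only finitely many new critical levels arise. The resulting integral has non-zero differential on an open dense set of full measure.

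The last two paragraphs of the proof of Proposition~\ref{prop:structure} apply and give \eqref{eq:loewner}. By \eqref{eq:residue}, $\D\sigma=\sum_j(1+O(\|\rho\|_{C^1}))\,\D r_j$. Integration gives the expansion of $\lambda_\rho$, and (a) follows.

\step{iv} Let $\lambda$ be as in (b). Below, ``small'' means tending to zero as $\lambda\to1$. By the openness of (C), Proposition~\ref{prop:structure} applies.

The eyes shrink to the directions $\alpha_j$, so $\theta_j-\alpha_j$ is small. By Lemma~\ref{lem:basic}(c), $\omega$ is small on a fixed circle $\Im\theta=T$. The functions $\cot(\theta-\alpha_j)$ are linearly independent there, so all $\xi_j$ are small.

Let $\theta(x,\zeta)$ be the leaf through $(0,\zeta)$, for $\zeta\in Y$. It stays close to $\zeta$ on bounded sets, and it is periodic by analytic continuation from $\I\infty$. Its mean $c(\zeta)$ differs from $e(\zeta)$ by a small bounded antiperiodic function. Moreover, $c\cdot e_j=w_j(0,\zeta)$ is holomorphic on the $j$-th disc. Hence $c$ has the form \eqref{eq:curve} with $\varphi$ small. For regular $\alpha_j$ we also put $w_j=c\cdot e_j$; its critical value $r_j$ is then constant.

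Fix $j$. By the maximum principle, $w_j(x,\theta)$ is close to $\cos(\theta-\alpha_j)$ on the disc. By \eqref{eq:residue}, $R=r_j-r_j(0)$ is small in $C^1$. The function $q=\sqrt{2(r_j-w_j)}$ is a coordinate on the fiber, and $q^2=v^2+2R(x)$ along the leaves. Split $p$ into its even and odd parts in $q$:
\[
p=A+Bq .
\]
Here $A$ and $B$ are smooth $\mathcal E$-valued $1$-forms, and $B$ is close to $\beta^0n_j$. Since $p$ is closed for both $v$ and $-v$, the forms $A$ and $Bq$ are closed.

We look for $\beta\in\mathcal E$, a function $y(x)$ and an $\mathcal E$-valued function $H(x)$, with $y(0)=0$ and $H(0)=0$, such that $Bq=\beta q\,\D y+\D(Hq^3)$. This means
\begin{equation}\label{eq:normal}
B=\beta\,\D y+(v^2+2R)\,\D H+3H\,\D R .
\end{equation}
First consider the line $x=sm/d_j$, where $m\in\Lambda$ and $m\cdot n_j=d_j$. On it we require $y-s$ and $H$ to be $d_j$-periodic. At the flat metric, the linearization is
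\[
(\dot\beta,\dot y',\dot H')\longmapsto\dot\beta+\beta^0\dot y'+v^2\dot H',
\]
where $\dot y'$ and $\dot H'$ are continuous with mean zero. It is an isomorphism onto $C(\R/d_j\Z,\mathcal E)$: take the mean, evaluate the remainder at $v=0$, and divide what is left by $v^2$. The implicit function theorem gives a unique solution close to $(\beta^0,s,0)$.

Keep this $\beta$. Evaluating \eqref{eq:normal} at $v^2=-2R$ expresses $\D y$ in terms of $H$. Dividing by $q^2$ then does the same for $\D H$. We obtain an affine total differential system with smooth coefficients.

This system is integrable. Indeed, $\D(Bq)=0$ gives $\D R\wedge B|_{q=0}=0$, and so $\D R\wedge\D y=0$. Differentiating $Bq=\beta q\,\D y+\D(Hq^3)$ now shows that its curvature $(K_y,K_H)$ satisfies $\beta K_y+q^2K_H=0$. Since $K_y$ is independent of $v$, both components vanish.

Thus $y$ and $H$ extend smoothly to $\R^2$, and $\D y$ is close to $n_j$ on bounded sets. The function $R$ is constant along the level curves of $y$, and those through a fundamental domain meet our line. Hence $R=\rho_j(y)$ there, for a smooth, $d_j$-periodic, $C^1$-small function $\rho_j$ with $\rho_j(0)=0$.

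Integrating $p$ from $0$ to $m$ gives \eqref{eq:period} with $\beta_j=\beta$. So $c$ is the curve constructed from $\rho$ in Step (ii). The function $S=\int_0^xp$ satisfies \eqref{eq:S} with $b_j=Hq^2$, and therefore \eqref{eq:hodo}. Uniqueness in Step (iii) gives $\lambda=\lambda_\rho$.

Finally, for the metric $\lambda_\rho$ itself, $(\beta_j,y_j,b_j/q_j^2)$ is the unique small solution of \eqref{eq:normal} on the line. Hence $\rho$ can be recovered from $\lambda_\rho$, which proves injectivity. \qed

\section{Concluding remarks and outlook}\label{sec:outlook}
Our results concern integrals analytic in the momenta and a fixed finite set of directions. They leave the following questions open.
\begin{itemize}
\item[(i)] Do (P) and (I) always imply (C)? The deformation is used only to obtain (C). A positive answer would extend Theorems~\ref{thm:1} and~\ref{thm:2} to all metrics with an integral analytic in the momenta.
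\item[(ii)] Can the neighborhood in Theorem~\ref{thm:1}(b) be chosen independently of $\mathcal D$?
\item[(iii)] Which large profiles give smooth metrics? The parametrization in Theorem~\ref{thm:3} is proved only near a flat metric.
\item[(iv)] The metrics $\lambda_\rho$ have a global smooth integral, and integrals analytic in the momenta on zones. We have not determined when the latter can be replaced by a single one.
\end{itemize}

\appendix
\section{Basic properties of complex tori}\label{app:A}
\begin{proof}[Proof of Lemma~\ref{lem:basic}]
With $z=x^1+\I x^2$ and $\mu=\E^{\I\theta}$, equation \eqref{eq:pde} becomes
\[
\mu_{\bar z}+\mu^2\mu_z=\mu\sigma_{\bar z}-\mu^3\sigma_z,\qquad|\mu|<1 .
\]
The solution $\mu\equiv0$ is the point $\infty$. The difference $\nu$ of two solutions satisfies $\nu_{\bar z}+\mu^2\nu_z=h\nu$ with $h$ locally bounded. By the similarity principle \cite{AIM}, $\nu$ vanishes identically or has isolated zeros of positive index. On a closed surface the indices of a function sum to zero. This proves (a).

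If $|\mu|\le k<1$, the $L^s$ theory of the Beltrami equation \cite{AIM} gives local $W^{1,s}$ bounds for some $s>2$. Schauder estimates then bound all derivatives. Together with (a), this proves (e).

Regard $p\cdot p=\E^{2\sigma}$ as an equation for closed complex $1$-forms in a H\"older space. Since $\Re p\wedge\Im p>0$, the rotated form $p^\perp$ defines a complex structure on $\T^2$. Up to a non-zero factor, $p\cdot\dot p$ is the $(0,1)$-part of $\dot p$. By Hodge theory the linearization is onto, and its kernel is the line of holomorphic differentials. A non-zero holomorphic differential on a torus has $\R$-independent periods. The holomorphic implicit function theorem gives (b), apart from injectivity, and gives persistence.

The same argument applies to $\tilde p\cdot\tilde p=\eps^2\E^{2\sigma}$ near the solution $\tilde p=\D z$, $\eps=0$, with one period fixed. It gives $p=\eps^{-1}(\D z+O(\eps^2))$ and $\mu=\frac12\eps\E^\sigma(1+O(\eps^2))$, holomorphically in $\eps$. Given injectivity of $w$, this proves (c).

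For (d), note that $|p|\le C+2|\Im p|$ and
\[
\langle|\Im p|^2\rangle\le\langle\Re p\wedge\Im p\rangle=\Re c\wedge\Im c\le|c|\min(|w|,|\Im c|).
\]
This gives the $L^2$ bound. The Hessian of the function $\phi$ from Section~\ref{sec:proof2} is at least $C^{-1}|u|/(1+|u|)$. With $s=|\Im p-\Im p'|$, it follows that
\[
C^{-1}\Big\langle\frac{s^3}{1+s}\Big\rangle\le\big\langle\Re(p-p')\wedge\Im(p-p')\big\rangle=\Re(c-c')\wedge\Im(c-c').
\]
The right side is at most $|c-c'|\min(|w-w'|,|\Im c-\Im c'|)$. This proves (d). It also proves the injectivity in (b), because $\Im p$ determines $p$.
\end{proof}

\section{Complex tori near a Diophantine torus}
We use the KAM theorem in the following form \cite{Bost,SZ}. For a fiberwise strictly convex Hamiltonian, a smooth invariant Lagrangian graph whose flow is smoothly conjugate to a Diophantine linear flow persists under $C^\infty$-small perturbations, with the same rotation vector. The graph and the conjugacy depend continuously on the perturbation. For geodesic flows we rescale the perturbed graph to unit speed.

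\begin{lem}\label{lem:bridge}
Suppose that a metric has such a graph. There is $\eta_0>0$ such that every nearby metric has a continuous path of complex tori $p_\eta$, $0<\eta\le\eta_0$, converging uniformly to the perturbed graph as $\eta\to0$. The endpoint $p_{\eta_0}$ depends continuously on the metric.
\end{lem}
\begin{proof}
In this proof, dot products and rotations of $1$-forms refer to the perturbed metric, and all constants are uniform. Let $p_0$ be the closed form of the graph. The conjugacy provides a closed form $p_1$ with $p_0\cdot p_1=0$ and $p_0\wedge p_1>0$. By the Diophantine condition, every equation $p_0\cdot q=h$ with smooth $h$ has a solution $q=\mathrm{const}\cdot p_0+\D u$. We can therefore choose closed real forms $p_2,\dots,p_7$ such that $P=\sum_{n=0}^7(\I\eta)^np_n$ satisfies
\[
P\cdot P=1+O(\eta^8)\ \text{ in }H^2,\qquad \Re P\wedge\Im P\asymp\eta .
\]

By Hodge theory, $P\cdot q=h$ has a unique closed solution whose period along a fixed non-trivial cycle vanishes. Write $q=aP^\perp+b\bar P^\perp$. Then $|b|\le C\eta^{-1}|h|$, and
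\[
0=\int q\wedge\bar q=\int(|a|^2-|b|^2)\,P\wedge\bar P .
\]
Hence $\|q\|_{L^2}\le C\eta^{-1}\|h\|_{L^2}$. The partial derivatives of $q$ are exact forms, so the same estimate applies to them. Two differentiations give $\|q\|_{H^2}\le C\eta^{-3}\|h\|_{H^2}$.

Since $H^2(\T^2)$ is an algebra, the contraction principle solves $(P+q)\cdot(P+q)=1$ with $\|q\|_{H^2}=O(\eta^5)$. The solution depends continuously on $\eta$ and on the metric. For small $\eta$, the form $p_\eta=P+q$ has $\Re p_\eta\wedge\Im p_\eta>0$, and it is smooth by elliptic regularity.
\end{proof}

\end{document}
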